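\documentclass[11pt]{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cov}{\mathit{cov}}
\newcommand{\NP}{\mathrm{NP}}

\begin{document}

\title{String Attractors within a Log-Log Factor of the Optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Many indexes for repetitive texts rest on a set of sampled positions such that
every substring has an occurrence containing a sample. Such a set is called a
string attractor. The $r$-index derives one from the runs of the
Burrows-Wheeler Transform, and every dictionary compressor yields another.
The size $\gamma$ of a smallest attractor is NP-hard to compute, and the
polynomial-time methods known for a text of length $n$ guarantee only a
logarithmic approximation. We give a deterministic polynomial-time algorithm
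that finds an attractor of size $O(\gamma\log\log n)$. It achieves the same
ratio when only a given set of patterns must be covered. For that problem we
prove that the ratio $\Theta(\log\log n)$ is optimal, even on binary texts,
unless NP has randomized quasi-polynomial-time algorithms. The lower bound is
geometric. We show that hitting axis-parallel rectangles with a smallest subset
of $N$ given points admits no constant-factor approximation unless
$\NP\subseteq\mathrm{BPP}$, and no $o(\log\log N)$-approximation under the
assumption above. This matches the algorithm of Aronov, Ezra and Sharir for a
problem where, to our knowledge, only APX-hardness was known.
\end{abstract}

\section{Introduction}

A highly repetitive text has few distinct substrings, and a few well-chosen
positions suffice to see all of them. Compressed indexes exploit this through
{\em primary occurrences}: some text positions are sampled, and a pattern is
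sought only among the occurrences that contain a sample. Gagie, Navarro and
Prezza \cite{GNP17} proved that the endpoints of the $r$ runs in the
Burrows-Wheeler Transform (BWT) give every substring a primary occurrence.
Their structures for extracting substrings and computing fingerprints need no
other property of the samples. The phrase borders of a Lempel-Ziv parse, of a
grammar, or of a bidirectional scheme can play the same role. It is then natural
to ask for the best sampling, whichever compressor it may come from.

Kempa and Prezza \cite{KP18} called any such sampling a {\em string attractor}.
The minimum size $\gamma$ of an attractor is, up to a constant factor, a lower
bound on $r$, on the number $z$ of Lempel-Ziv phrases, and on the sizes of the
smallest grammar and bidirectional scheme. Any attractor can be turned into an
index \cite{NP19,CEKNP21}, and $\gamma$ has become a standard yardstick for
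repetitiveness. It is, however, NP-hard to compute, and also to approximate
within some constant factor \cite{KP18}.

The known ways around this hardness all lose a logarithm. The greedy algorithm
for set cover gives ratio $O(\log n)$ \cite{KP18}. Both $z$ and $r$ can exceed
$\gamma$ by a factor $\Omega(\log n)$ \cite{GNP17,MRRRS21}. The substring
complexity $\delta\le\gamma$ \cite{RRRS13,CEKNP21}, the usual computable
substitute, can fall short of $\gamma$ by the same factor \cite{KNP23}. Other
work verifies attractors or covers only short substrings \cite{KPPR18}, uses
exponential-time solvers \cite{BGIKKN22}, or treats particular string
families \cite{MRRRS21,BBGKMO26}. Algorithms for the related problem of finding
small bidirectional schemes are studied by Shibata and Bannai \cite{SB26}.

We also consider a more general problem. Given a set $\PP$ of substrings, a
{\em $\PP$-attractor} has to provide primary occurrences only for the patterns
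in $\PP$. This includes the bounded-length and fixed-length attractors studied
before \cite{KP18,KPPR18}, as well as samplings for a known set of queries.
The problem turns out to contain a classical geometric one: given $N$ points and
some axis-parallel rectangles in the plane, choose the fewest of the points so
that every rectangle contains one. We call it {\em rectangle hitting set}.
Aronov, Ezra and Sharir \cite{AES10} approximate its optimum $\mathit{opt}$
within $O(\log\log\mathit{opt})$. Pach and Tardos \cite{PT13} showed that the
$\varepsilon$-net bound behind that algorithm is tight, but this does not
exclude other algorithms. The strongest hardness result we know of is
APX-hardness \cite{CG14}.

\begin{table}[t]
\begin{center}
\begin{tabular}{l|c|c}
Problem & ~Ratio achieved~ & Ratio excluded \\
\hline
Attractor & $O(\log n)$ \cite{KP18} & some constant \cite{KP18} \\
~~~{\bf This paper (Thm.~\ref{thm:alg})} & $O(\log\log n)$ & \\
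\hline
$\PP$-attractor & $O(\log n)$, by set cover & some constant \cite{KP18} \\
~~~{\bf This paper (Thms.~\ref{thm:alg}, \ref{thm:text})}~
   & $O(\log\log n)$ & $o(\log\log n)$ \\
\hline
Rectangle hitting set & ~$O(\log\log\mathit{opt})$ \cite{AES10}~
   & ~some constant \cite{CG14} \\
~~~{\bf This paper (Thm.~\ref{thm:rect})} & & $o(\log\log N)$ \\
\end{tabular}
\end{center}
\caption{Polynomial-time approximability. The earlier lower bounds assume
$\mathrm{P}\ne\NP$. The new ones assume that NP has no randomized
quasi-polynomial-time algorithms.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} compares the earlier bounds with ours. We obtain the
following results.

\begin{enumerate}
\item We find, in deterministic polynomial time, a $\PP$-attractor within a
factor $O(\log\log n)$ of the smallest, for any $\PP$. In particular we find an
attractor of size $O(\gamma\log\log n)$. To our knowledge this is the first
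$o(\log n)$-approximation of $\gamma$.
\item We prove that rectangle hitting set has no constant-factor approximation
unless $\NP\subseteq\mathrm{BPP}$, and that the ratio $\Theta(\log\log N)$ is
optimal unless NP has randomized quasi-polynomial-time algorithms.
\item We transfer both lower bounds to $\PP$-attractors on binary texts, which
determines the approximability of that problem up to a constant factor.
\item We show that the fractional attractor size $\gamma^*$, which is computable
in polynomial time, satisfies
$\delta\le\gamma^*\le\gamma=O(\gamma^*\log\log n)$.
\end{enumerate}

The lower bounds do not cover the case where $\PP$ contains all the substrings.
Whether $\gamma$ itself can be approximated within a constant remains open.

Result 1 rounds a fractional attractor of weight $W$. There can be $\Theta(n^2)$
patterns to cover, and this is where generic rounding loses a factor $\log n$.
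We replace the patterns by $O(W\log^4 n)$ sets of positions, each of constant
weight, such that hitting these sets suffices. The greedy algorithm then loses
only the logarithm of $\log^4 n$. Replacing ranges by a few heavy subsets is an
idea from geometric $\varepsilon$-nets \cite{AES10,MR17}. To apply it to
strings, we cut each pattern at a point chosen as in string synchronizing sets
\cite{KK19}, and decompose the search for its two halves over pairs of heavy
paths \cite{ST83,GGN13}. Result 4 is a consequence of this analysis.

For Result 2 we replace each vertex of a hard hypergraph by many points and each
edge by many rectangles. The rectangles are defined by prefixes of the two
coordinates, and small solutions are excluded by a union bound over many random
levels, as in the lower bounds of Chen et al.~\cite{CPST09} and of Pach and
Tardos \cite{PT13}. The new step makes this arrangement reproduce an
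{\em arbitrary} hypergraph. We write the name of an edge in a digit of the first
coordinate, masked by a digit of the second. Only the rectangles of one level
fix both digits, so the edges used at different levels do not interfere.
Result 3 follows by writing the two coordinates on the two sides of a marker.

\section{Basic Concepts}

\subsection{Strings and Periods}

The text is a string $T[1..n]$ over an arbitrary ordered alphabet. We assume
$n\ge 12$. A substring of length $\tau$ is a {\em $\tau$-mer}. A string $S$ has
{\em period} $p\ge1$ if $S[i]=S[i+p]$ whenever both sides are defined. Two
overlapping occurrences of $S$ are therefore at least its smallest period apart.
We use the following standard consequence of the theorem of Fine and Wilf
\cite{FW65}, which we call the {\em overlap property}: if two intervals of a
string have periods $p$ and $q$ and share at least $p+q$ positions, then their
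union has period $\gcd(p,q)$.

\subsection{Hitting Sets}

A {\em hitting set} of a family of nonempty sets is a set that intersects all of
them. A {\em fractional} hitting set gives nonnegative weights to the elements
so that each set weighs at least $1$. If the elements have nonnegative costs and
there are $h$ sets, the greedy algorithm finds a hitting set that costs at most
$1+\ln h$ times any fractional one \cite{Chv79}.

We also need McDiarmid's inequality \cite{McD89}. If $Y$ is a function of $s$
independent random variables, and changing one of them changes $Y$ by at most
$B$, then $\Pr[Y\le \mathrm{E}[Y]-a]\le\exp(-2a^2/(sB^2))$ for all $a>0$.

\subsection{Attractors}

For a nonempty substring $P$ of $T$, let $\cov(P)$ be the set of text positions
that lie inside some occurrence of $P$. Let $\PP$ be a nonempty set of such
substrings, which we call {\em patterns}. A {\em $\PP$-attractor} is a hitting
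set of $\{\cov(P) : P\in\PP\}$. We write $\gamma_\PP$ for its minimum size and
$\gamma^*_\PP$ for the minimum weight of a fractional hitting set. Thus
$1\le\gamma^*_\PP\le\gamma_\PP$. We omit $\PP$ when it contains all the nonempty
substrings. Since $|\PP|\le n^2$, an optimal fractional solution can be found in
polynomial time by linear programming.

Finally, if $T$ has $d_k$ distinct $k$-mers, its {\em substring complexity} is
$\delta=\max_k d_k/k$.

\section{Splitting the Patterns} \label{sec:split}

In this section we choose, for every pattern, one point at which to cut it, so
that a typical text position is close to few cuts. Lemma~\ref{lem:aperiodic}
handles the patterns without a short period and Lemma~\ref{lem:periodic} handles
the others. Lemma~\ref{lem:links} collects the outcome.

Throughout Sections~\ref{sec:split} and \ref{sec:alg}, $x_1,\ldots,x_n$ is an
optimal fractional $\PP$-attractor with every value rounded up to a multiple of
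$1/n$. Its total weight $W$ satisfies $1\le W\le\gamma^*_\PP+1\le2\gamma^*_\PP$.
The weight of a set of positions is the sum of their values $x_y$.

\begin{definition}
A {\em link} is a pair $(y,u)$ of text positions, and its weight is $x_y$.
A {\em split} of $P$ is a factorization $P=\alpha\beta$ with $\beta$ nonempty.
The link $(y,u)$ {\em witnesses} the split if $P$ has an occurrence that starts
at $u-|\alpha|$ and contains position $y$.
\end{definition}

\begin{definition}
A set $\GG$ of links {\em serves} $P$ if $P$ has a split such that:
\begin{enumerate}
\item For each position $y$, at most $16$ links $(y,u)\in\GG$ witness the split.
\item The positions $y$ for which at least one does have total weight at least
$1/2$.
\end{enumerate}
\end{definition}

For $\tau=4,8,16,\ldots$, let $\PP_\tau$ be the set of patterns with
$2\tau\le|P|<4\tau$. We call a string {\em $\tau$-periodic} if it has a period
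at most $\tau/4$.

\begin{lemma} \label{lem:aperiodic}
We can compute in polynomial time a set of links of total weight $O(W\log n)$
that serves every pattern of $\PP_\tau$ that is not $\tau$-periodic.
\end{lemma}
\begin{proof}
Call a $\tau$-mer {\em critical} if it is not $\tau$-periodic but its prefix or
its suffix of length $\tau-1$ is. Critical $\tau$-mers are sparse in $T$. Suppose
that two with $\tau$-periodic prefixes start at positions $i<j\le i+\tau/4$.
These prefixes share at least $3\tau/4-1\ge\tau/2$ positions, so their union is
$\tau$-periodic. The union contains $T[i..i+\tau-1]$, a contradiction. The case
of suffixes is symmetric. Hence at most $64$ critical $\tau$-mers start within
any $8\tau$ consecutive positions.

We want a set $A$ of $\tau$-mers such that each of our patterns contains one.
Give each distinct $\tau$-mer $a$ of $T$ the cost
$$ \sum_{y} x_y\cdot|\{u ~:~ |u-y|<4\tau \textrm{ and } T[u..u+\tau-1]=a\}|. $$
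Assign the fractional value $1$ to the critical $\tau$-mers and $4/\tau$ to all
the others. This assignment costs at most $W(64+8\tau\cdot4/\tau)=96W$.

To see that it is feasible, take a pattern $P\in\PP_\tau$ that is not
$\tau$-periodic. By the overlap property, not all of its $\tau$-mers are
$\tau$-periodic. If some are, then $P$ has two consecutive $\tau$-mers of which
exactly one is $\tau$-periodic, and the other is critical. If none is, then the
first $\tau/4$ of them are distinct, because two equal ones would have a period
below $\tau/4$. In both cases the distinct $\tau$-mers of $P$ have total value
at least $1$.

The greedy algorithm thus finds a set $A$ of cost $O(W\log n)$. We take the
links $(y,u)$ with $|u-y|<4\tau$ and $T[u..u+\tau-1]\in A$, whose total weight
is the cost of $A$. We split $P$ just before an occurrence in $P$ of a member of
$A$. Since $|P|<4\tau$, every $y\in\cov(P)$ has a witness, and $\cov(P)$ weighs
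at least $1$. The occurrences of $P$ that contain $y$ start more than $\tau/4$
apart, so there are at most $16$ of them.
\qed
\end{proof}

\begin{lemma} \label{lem:periodic}
We can compute in polynomial time a set of links of total weight at most $8W$
that serves every $\tau$-periodic pattern of $\PP_\tau$.
\end{lemma}
\begin{proof}
A {\em stretch} is a maximal $\tau$-periodic interval of $T$ of length at least
$2\tau$. Two stretches share fewer than $\tau/2$ positions, so a position lies in
at most two of them. Consider a stretch with smallest period $p$. Its {\em root}
is its lexicographically smallest $p$-mer, and its {\em marks} are the positions
where the occurrences of the root inside the stretch start. The root is
primitive, so consecutive marks are exactly $p$ apart. For each position $y$ of
the stretch we take the links $(y,u)$ such that $u$ is a mark with $|u-y|<p$, or
one of the last two marks. Overall, each $y$ receives at most $8$ links.

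Let $P\in\PP_\tau$ have smallest period $p\le\tau/4$. Each occurrence of $P$ lies
in a stretch. By the overlap property, this stretch has smallest period $p$, and
its root is the smallest $p$-mer of $P$. We consider two splits of $P$, just
before the first and just before the last occurrence of the root in $P$.

Take $y\in\cov(P)$ and an occurrence of $P$ containing $y$. Shift the occurrence
to the right in steps of $p$ for as long as it stays in its stretch and starts
at or before $y$. It still contains $y$. There are two cases.

(i) It now starts in $[y-p+1..y]$. Its first root then starts at a mark $u$ with
$|u-y|<p$, and $(y,u)$ witnesses the first split.

(ii) It starts earlier. Then fewer than $p$ positions of the stretch follow it.
Fewer than $p$ positions of $P$ follow the last root of $P$, so this root starts
at one of the last two marks. The corresponding link witnesses the second split.

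Every position of $\cov(P)$ thus has a witness for one of the two splits, and
one of the splits accounts for weight at least $1/2$.
\qed
\end{proof}

The patterns shorter than $8$ are served by the links $(y,u)$ with $0\le y-u<7$,
using the split with $\alpha$ empty. As there are $O(\log n)$ values of $\tau$,
we obtain the following.

\begin{lemma} \label{lem:links}
We can compute in polynomial time $O(\log n)$ sets of links, of overall weight
$O(W\log^2 n)$, such that every pattern is served by one of them.
\end{lemma}

\section{Finding a Small Attractor} \label{sec:alg}

In this section we replace the sets $\cov(P)$ by a much smaller family.
Lemma~\ref{lem:sweep} solves a problem of this kind for intervals with
priorities. Lemma~\ref{lem:family} reduces the witnesses of a split to that
problem, and Theorem~\ref{thm:alg} follows by running the greedy algorithm on
the resulting family.

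\begin{lemma} \label{lem:sweep}
Consider $M$ items, each with an integer priority $h_i$ and an integer interval
$[d_i..e_i]$. A {\em query} $(s,t)$ selects the items with $h_i\ge s$ and
$d_i\le t\le e_i$. For any integer $k\ge1$, we can compute in polynomial time at
most $3M/k$ sets of $k$ items each, such that every query selecting at least
$3k$ items selects all the items of one of the sets.
\end{lemma}
\begin{proof}
Rank the items by decreasing priority, breaking ties in a fixed way. An item is
{\em active} at time $t$ if $d_i\le t\le e_i$. A query $(s,t)$ that selects at
least $3k$ items selects the top $3k$ items active at $t$.

We scan, in increasing order, the times at which at least $3k$ items are active.
If the most recently created set is contained in the top $3k$ active items, we
do nothing. Otherwise, or if no set exists yet, we create a new one: among the
top $2k$ active items, we take the $k$ with the largest $e_i$. The resulting
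sets have the required property.

Suppose that two consecutive sets are created at times $t<t'$. One possibility
is that a member of the first is no longer active at $t'$. Then the $k$ items
that were passed over at time $t$ all have $t\le e_i<t'$. The other possibility
is that a member has dropped from the top $2k$ to below the top $3k$. Then more
than $k$ items have $t<d_i\le t'$. Each of the $2M$ endpoints is counted for at
most one pair $t,t'$, so there are at most $1+2M/k$ sets. This is at most $3M/k$
if $M\ge3k$, and otherwise no set is created.
\qed
\end{proof}

\begin{lemma} \label{lem:family}
We can compute in polynomial time a family $\FF$ of $O(W\log^4 n)$ sets of text
positions, each of weight at least $1/384$, such that $\cov(P)$ contains a
member of $\FF$ for every $P\in\PP$.
\end{lemma}
\begin{proof}
Divide each set of links of Lemma~\ref{lem:links} into two {\em halves}, one with
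the links that have $y\ge u$ and one with those that have $y<u$. Replace each
link $(y,u)$ by $nx_y$ identical {\em items}. There are $O(nW\log^2 n)$ items in
all. For each pattern, the split by which it is served is witnessed by at least
$n/4$ items of one half. We set $k=\lfloor n/12\rfloor$, so that $3k\le n/4$ and
$k\ge n/24$.

Build the trie of the reversed prefixes of $T$ and the trie of its suffixes,
without compacting them. A split $\alpha\beta$ corresponds to the node of
$\alpha$ reversed in the first trie and the node of $\beta$ in the second. An
item $(y,u)$ with $y\ge u$ witnesses the split if and only if:
\begin{enumerate}
\item The node of $\alpha$ reversed lies on the path from the root to the node
of $T[1..u-1]$ reversed.
\item The node of $\beta$ lies on the path from the root to the node of
$T[u..n]$, at depth at least $y-u+1$.
\end{enumerate}

Decompose both tries into heavy paths \cite{ST83}. They have $O(n^2)$ nodes, so
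a path from the root meets $O(\log n)$ heavy paths, each in an initial segment.
Fix a heavy path $\Pi$ of the first trie and a heavy path $\Pi'$ of the second.
Call an item {\em relevant} if some node of $\Pi$ satisfies condition 1 and some
node of $\Pi'$ satisfies condition 2. For a relevant item, the former nodes are
those of $\Pi$ up to some depth $h$, and the latter are those of $\Pi'$ in some
range of depths $[d..e]$. Therefore, if the two nodes of a split lie on $\Pi$
and $\Pi'$, its witnesses are exactly the relevant items selected by the query
$(|\alpha|,|\beta|)$ in the sense of Lemma~\ref{lem:sweep}.

For the items with $y<u$ the two tries exchange their roles. The depth
restriction becomes $|\alpha|\ge u-y$, and there is none on $\beta$.

We apply Lemma~\ref{lem:sweep} separately to each half and each pair of heavy
paths. An item is relevant for $O(\log^2 n)$ pairs, so we obtain
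$O(nW\log^4 n/k)=O(W\log^4 n)$ sets of items. We replace each by the set of its
positions $y$, and let $\FF$ consist of the results that weigh at least $1/384$.

Now take a pattern $P$. One of the sets of $k$ items consists only of witnesses
of its split, all from a set of links that serves $P$. Their positions lie in
$\cov(P)$. A position $y$ accounts for at most $16\,nx_y$ of these items, so the
positions weigh at least $k/(16n)\ge1/384$. Hence they form a member of $\FF$.
\qed
\end{proof}

\begin{theorem} \label{thm:alg}
Given a text $T[1..n]$ and a set $\PP$ of its substrings, we can compute in
deterministic polynomial time a $\PP$-attractor of size
$O(\gamma^*_\PP\log\log n)$. In particular, we can compute a string attractor of
size $O(\gamma\log\log n)$.
\end{theorem}
\begin{proof}
Any hitting set of the family $\FF$ of Lemma~\ref{lem:family} is a
$\PP$-attractor. Draw a position $y$ with probability $x_y/W$. It hits each member
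of $\FF$ with probability at least $1/(384W)$. So, for any subfamily of $\FF$,
some position hits at least that fraction of its members.

We repeatedly choose the position that hits the most members not yet hit. After
$j$ choices at most $|\FF|\,e^{-j/(384W)}$ members remain. Since
$|\FF|=O(W\log^4 n)$, at most $W$ remain after $O(W\log\log n)$ choices, and we
hit these with one position each. Finally, $W\le2\gamma^*_\PP$.
\qed
\end{proof}

\section{Hitting Rectangles} \label{sec:rect}

In this section we show that rectangle hitting set is hard to approximate. We
start from hypergraphs of small degree, Lemma~\ref{lem:source}. We then describe
a random arrangement of points and rectangles whose rectangles are copies of the
edges, Lemma~\ref{lem:cells}. Lemma~\ref{lem:sound} shows that the arrangement
has no hitting sets much smaller than those inherited from the hypergraph, and
Theorem~\ref{thm:rect} states the conclusion.

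The first lemma is the set cover reduction of Lund and Yannakakis \cite{LY94},
with the degrees made explicit as in Trevisan \cite{Tre01}. We verify its
parameters in Appendix~\ref{app:source}.

\begin{lemma} \label{lem:source}
There is a constant $k_0\ge4$ with the following property. Given a CNF formula
of size $\nu$ and an integer $k$ with $k_0\le k\le\log\nu$, we can build in time
$\nu^{O(k)}$ a hypergraph $H=(V,E)$ with nonempty edges, and integers $t$ and
$B=2^{O(k)}$, such that:
\begin{enumerate}
\item Each vertex lies in at most $B$ edges, and $|V|\le Bt$.
\item If the formula is satisfiable, $H$ has a hitting set of size $t$.
\item Otherwise, every hitting set of $H$ has size more than $(k/4)\,t$.
\end{enumerate}
\end{lemma}

\subsection{The Arrangement}

Let $H$, $t$ and $B$ satisfy item 1. We add {\em dummy} singleton edges, possibly
repeated, until every vertex lies in exactly $B$ edges. Dummy edges will not
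have to be hit, and ``hitting set of $H$'' always refers to the original edges.
We name the $m$ edges, dummy or not, by the elements of $\mathbb{Z}_m$, and set
$$ L=4B^5, \qquad N=|V|\,B\,m^L, \qquad t'=t\,B\,m^L. $$

The $N$ {\em points} are the triples $(v,j,\rho)$ with $v\in V$, $1\le j\le B$
and $\rho=(\rho_1,\ldots,\rho_L)\in\mathbb{Z}_m^L$. We say that such a point lies
{\em over} $v$. Each point receives further digits
$\lambda_1,\ldots,\lambda_L\in\mathbb{Z}_m$, one per {\em level}. For
$1\le i\le L$:
\begin{itemize}
\item an {\em $i$-class} is the set of points with given values of
$\lambda_1,\ldots,\lambda_{i-1}$ and $\rho_i,\ldots,\rho_L$;
\item an {\em $i$-cell} is the set of points with given values of
$\lambda_1,\ldots,\lambda_i$ and $\rho_i,\ldots,\rho_L$.
\end{itemize}
There are $m^L$ classes at each level, and each is divided into $m$ cells.

At level $i$, every $i$-class will contain exactly $B$ points over each vertex
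$v$. Independently for each $i$-class and each $v$, we choose a uniformly random
bijection between those $B$ points and the $B$ edges that contain $v$. A point
matched with edge $e$ receives the digit
$$ \lambda_i ~=~ e+\rho_i \pmod m. $$
Accordingly, we call $\lambda_i-\rho_i$ the {\em edge of} an $i$-cell.

\begin{lemma} \label{lem:cells}
Every $i$-class contains exactly $B$ points over each vertex. Every $i$-cell
consists of exactly one point over each vertex of its edge.
\end{lemma}
\begin{proof}
The first claim is immediate for $i=1$. If it holds at level $i$, then the
bijections exist, and they give the second claim at that level. An $(i+1)$-class
is the union of $m$ different $i$-cells, obtained by letting $\rho_i$ range over
$\mathbb{Z}_m$ while the other digits, including $\lambda_i$, stay fixed. The
edges $\lambda_i-\rho_i$ of these cells are all the $m$ edges, once each. Each
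vertex lies in $B$ edges, so the first claim holds at level $i+1$.
\qed
\end{proof}

We place each point in the plane at the coordinates whose base-$m$ digits, from
most to least significant, are
$$ \lambda_1\lambda_2\ldots\lambda_L \qquad\textrm{and}\qquad
   \rho_L\rho_{L-1}\ldots\rho_1. $$
A cell prescribes a prefix of each coordinate, so it is the set of points in an
axis-parallel rectangle. A cell is {\em required} if its edge is not dummy. The
instance consists of the points and of the rectangles of the required cells at
all levels. Points at the same location belong to the same cells, so merging
them does not change the optimum.

\subsection{The Size of the Hitting Sets}

If $H$ has a hitting set of size $t$, then the $t'$ points over its vertices hit
every required cell, by Lemma~\ref{lem:cells}. The converse holds up to a
constant factor.

\begin{lemma} \label{lem:sound}
Suppose that every hitting set of $H$ has size more than $Gt$, where $G\ge1$.
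Then, with probability at least $1-(2/e)^N$, every set of points that hits all
the required cells has size more than $Gt'/4$.
\end{lemma}
\begin{proof}
Fix a set $X$ of at most $Gt'/4$ points before any bijection is chosen. Fix a
level $i$ and condition on the earlier levels, which determines the $i$-classes.
In a given $i$-class, let $\xi_v$ be the fraction of the $B$ points over $v$ that
belong to $X$. The average of $\sum_v\xi_v$ over the $m^L$ classes is
$|X|/(Bm^L)\le Gt/4$. Hence at least half of the classes are {\em light}, meaning
that $\sum_v\xi_v\le Gt/2$.

Consider a light class, and let $Y$ be the number of its required cells that $X$
misses. The cell of edge $e$ takes a uniformly random point over each $v\in e$,
independently for different $v$. Therefore
$$ \mathrm{E}[Y] ~=~ \sum_{e\in E}\,\prod_{v\in e}(1-\xi_v), $$
where $E$ is the set of original edges. This is also the expected number of edges
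missed by a random set $R\subseteq V$ that includes each $v$ independently with
probability $\xi_v$. Adding to $R$ one vertex from each missed edge gives a
hitting set of $H$. So $\mathrm{E}[|R|]+\mathrm{E}[Y]>Gt$, and thus
$\mathrm{E}[Y]>Gt/2\ge t/2$.

The variable $Y$ depends on $|V|$ independent bijections, and changing one of
them affects at most $B$ cells. McDiarmid's inequality and $t\ge|V|/B$ give
$$ \Pr[Y=0] ~\le~ \exp\left(-\frac{t^2}{2|V|B^2}\right)
            ~\le~ \exp\left(-\frac{|V|}{2B^4}\right). $$

Different classes use independent bijections. Whatever happened at the earlier
levels, $X$ thus hits all the required $i$-cells with probability at most
$\exp(-m^L|V|/(4B^4))$. The probability that it does so at all $L=4B^5$ levels is
at most $\exp(-Bm^L|V|)=e^{-N}$. There are at most $2^N$ choices for $X$, and the
claim follows by a union bound.
\qed
\end{proof}

\begin{theorem} \label{thm:rect}
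Consider polynomial-time algorithms, possibly randomized, for rectangle hitting
set on $N$ points.
\begin{enumerate}
\item None achieves a constant approximation ratio, unless
$\NP\subseteq\mathrm{BPP}$.
\item There is a constant $c>0$ such that none achieves ratio $c\log\log N$,
unless NP has randomized algorithms running in time $2^{(\log\nu)^{O(1)}}$ on
inputs of size $\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply the construction to the hypergraph of Lemma~\ref{lem:source}. We have
$m=\nu^{O(k)}$ and $L=2^{O(k)}$, so the instance has size $\nu^{2^{O(k)}}$, and
it is built in time polynomial in that bound. If the formula is satisfiable, the
optimum is at most $t'$. Otherwise, by Lemma~\ref{lem:sound} with $G=k/4$, it
exceeds $(k/16)\,t'$ with probability at least $1-(2/e)^N$. An algorithm with
ratio at most $k/16$ therefore decides satisfiability with bounded error.

For item 1, take $k$ to be a large enough constant, so that the reduction runs in
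polynomial time. For item 2, take $k=\lceil\log\log\nu\rceil$. Then the instance
has size $2^{(\log\nu)^{O(1)}}$, and $\log\log N\le Ck$ for a constant $C$. We
set $c=1/(16C)$.
\qed
\end{proof}

Since $\mathit{opt}\le N$, item 2 shows that the ratio of Aronov et
al.~\cite{AES10} is optimal up to a constant factor. The theorem concerns the
problem with given candidate points. It says nothing about piercing rectangles
with points placed anywhere in the plane.

\section{Limits on Approximating Attractors} \label{sec:limits}

In this section we encode the arrangement of Section~\ref{sec:rect} in a binary
text, which shows that Theorem~\ref{thm:alg} is optimal for general pattern sets.
We then place $\gamma^*$ among the other repetitiveness measures.

\subsection{Lower Bounds for Pattern Sets}

\begin{lemma} \label{lem:encode}
From the arrangement of Section~\ref{sec:rect} we can build, in polynomial time,
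a binary text of length $O(NL\log m)$ and a set $\PP$ of equally long patterns,
such that $\gamma_\PP$ and $\gamma^*_\PP$ are the integral and the fractional
optimum of the arrangement.
\end{lemma}
\begin{proof}
Write each digit with $\lceil\log m\rceil$ bits, and insert a $0$ after every
bit. Let the {\em marker} $\bullet$ be the string $110$. The text is the
concatenation, over all the points, of the words
$$ \lambda_L\ldots\lambda_2\lambda_1\;\bullet\;\rho_L\rho_{L-1}\ldots\rho_1. $$
For each required $i$-cell we take the pattern
$$ \lambda_i\ldots\lambda_2\lambda_1\;\bullet\;\rho_L\rho_{L-1}\ldots\rho_i. $$
All the patterns have $L+1$ digits and one marker. The string $11$ occurs only at
the markers, so an occurrence of a pattern aligns its marker with that of a word
and lies inside that word. Hence the pattern of a cell occurs exactly in the
words of the points of the cell, and always contains the marker.

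Any position of an attractor, or any fractional weight, can therefore be moved to
the first position of the marker of its word without uncovering a pattern. The
solutions supported on these positions are exactly the hitting sets, integral or
fractional, of the required cells.
\qed
\end{proof}

\begin{theorem} \label{thm:text}
Both statements of Theorem~\ref{thm:rect} hold, with $n$ in place of $N$, for the
problem of finding a smallest $\PP$-attractor of a text of length $n$. They hold
even if the text is binary and all the patterns have the same length.
\end{theorem}
\begin{proof}
Follow the proof of Theorem~\ref{thm:rect} and apply Lemma~\ref{lem:encode}.
The length of the text is still $\nu^{2^{O(k)}}$.
\qed
\end{proof}

Relative to the fractional optimum, the bound of Theorem~\ref{thm:alg} is tight
without any complexity assumption. This is the counterpart for strings of the
result of Pach and Tardos \cite{PT13}.

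\begin{theorem} \label{thm:gap}
There is an infinite family of binary texts, with pattern sets $\PP$, for which
$\gamma_\PP=\Omega(\gamma^*_\PP\log\log n)$.
\end{theorem}
\begin{proof}
For $k\ge2$, let $H$ have $2k$ vertices, and let its edges be all the sets of $k$
vertices. Take $t=2$ and $B=\binom{2k-1}{k-1}\ge k$, so that item 1 of
Lemma~\ref{lem:source} holds. A hitting set of $H$ needs $k+1>(k/2)\,t$ vertices.
By Lemma~\ref{lem:sound}, some outcome of the construction has optimum more than
$kt'/8$. On the other hand, every required cell has $k$ points, so giving weight
$1/k$ to each point is a fractional solution of weight $N/k=t'$. The text of
Lemma~\ref{lem:encode} has length $n\le2^{2^{O(k)}}$, so $k=\Omega(\log\log n)$.
\qed
\end{proof}

\subsection{Measuring Repetitiveness in Polynomial Time}

\begin{theorem} \label{thm:measure}
The measure $\gamma^*$ can be computed in polynomial time, and every text
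satisfies
$$ \delta ~\le~ \gamma^* ~\le~ \gamma ~=~ O(\gamma^*\log\log n). $$
\end{theorem}
\begin{proof}
Only the first inequality remains to be shown. A position lies in $\cov(P)$ for
at most $k$ distinct $k$-mers $P$. Adding up the constraints of all the $k$-mers
in an optimal fractional solution gives $d_k\le k\gamma^*$.
\qed
\end{proof}

There are texts with $\gamma=\Omega(\delta\log n)$ \cite{KNP23}, and on them
Theorem~\ref{thm:measure} gives $\gamma^*=\Omega(\delta\log n/\log\log n)$. The
logarithmic gap between $\delta$ and $\gamma$ is therefore not an obstacle to
measuring $\gamma$: all but a factor $O(\log\log n)$ of it is visible to a linear
program.

Theorems~\ref{thm:text} and \ref{thm:gap} do not extend to $\gamma$ by the same
construction. When all the substrings are patterns, the union of two overlapping
occurrences must be covered as well, and a position that covers the union covers
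one of the two. In our text this adds, among others, the whole word of every
point as a pattern, and the reduction no longer applies. Our algorithm makes no
use of this closure under unions. By Theorem~\ref{thm:text}, and under its
assumption, any $o(\log\log n)$-approximation of $\gamma$ must rely on a property
of this kind, which arbitrary pattern sets lack.

\appendix

\section{Hard Hypergraphs of Small Degree} \label{app:source}

We prove Lemma~\ref{lem:source}, following Lund and Yannakakis \cite{LY94}.

A {\em projection game} is a bipartite graph with a map $\pi_d$ from left labels
to right labels on each edge $d$. A labeling of the nodes {\em satisfies} $d$ if
$\pi_d$ sends the label of its left end to the label of its right end. We use the
following consequence of the PCP theorem and parallel repetition
\cite{ALMSS98,Raz98,Fei98}. There is a constant $c_0>0$ such that, for every
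$k\ge1$, a formula of size $\nu$ can be turned in time $\nu^{O(k)}$ into a
projection game with left degree $3^k$, right degree $5^k$, $7^k$ left labels and
$2^k$ right labels. If the formula is satisfiable, some labeling satisfies all
the edges. Otherwise no labeling satisfies more than a fraction $2^{-c_0k}$ of
them.

Replace each left node by $3^k$ copies, each right node by $5^k$ copies, and each
edge by all the edges between the copies of its ends. The graph becomes
$15^k$-regular. The best satisfiable fraction does not change, since from a
labeling of the copies we can give each original node the label of a random copy.
Let $t$ be the number of nodes of the new graph.

We need a set $Z$ of binary vectors, indexed by the right labels, such that every
assignment of bits to at most $k$ indices is matched by some vector of $Z$. There
are $2^{O(k^2)}$ such assignments, and a random vector matches each with
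probability at least $2^{-k}$. Choosing vectors one by one with the method of
conditional expectations gives $|Z|=O(k^22^k)$, in time
$2^{O(k^2)}\le\nu^{O(k)}$.

The vertices of $H$ are the pairs $(w,a)$, where $w$ is a node and $a$ is a label
for its side. For each edge $d=(w,w')$ of the game and each $\zeta\in Z$, the
hypergraph has the edge
$$ \{(w,a) : \zeta[\pi_d(a)]=1\} ~\cup~ \{(w',b) : \zeta[b]=0\}, $$
which is nonempty. With $B=15^k|Z|=2^{O(k)}$, each vertex lies in at most $B$
edges and $|V|\le7^kt\le Bt$. A labeling that satisfies the whole game gives a
hitting set of size $t$.

Conversely, suppose that $H$ has a hitting set of size at most $kt/4$. It gives
each node a list of labels. The graph is regular, so the two lists of a game edge
have total length at most $k/2$ on average, and at most $k$ for at least half of
the edges. Such an edge $d=(w,w')$ has labels $a$ and $b$ in its two lists with
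$\pi_d(a)=b$. Otherwise some $\zeta\in Z$ would be $0$ at $\pi_d(a)$ for every $a$
in the list of $w$ and $1$ at every $b$ in the list of $w'$, and the
corresponding edge of $H$ would be missed.

Labeling each node with a random element of its list, or arbitrarily if the list
is empty, satisfies each such edge with probability at least $4/k^2$. Some
labeling therefore satisfies a fraction $2/k^2$ of all the edges. For $k$ at
least a constant $k_0$, this exceeds $2^{-c_0k}$, so the formula is satisfiable.
\qed

\end{document}
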